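\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\Kh}{\widehat{\mathbb K}}
\newcommand{\F}{\mathbb F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\Yt}{\widetilde Y}
\newcommand{\id}{\mathrm{id}}

\title{A criterion for the convergence of formal CR equivalences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32H02, 32V40, 34M40}
\keywords{Formal CR mapping, Artin approximation, regular singularity.}

\begin{document}

\begin{abstract}
We determine when Artin approximation holds for formal equivalences of a holomorphically nondegenerate real-analytic hypersurface $M\subset\C^N$ at a nonminimal point $p$. It holds if and only if the infinitesimal automorphisms of $M$ defined in a sector at $p$ have moderate growth, and then every formal equivalence converges. Moderate growth remains sufficient in every codimension, even at CR singular points, provided the submanifold is generic, minimal and finitely nondegenerate at points arbitrarily close to $p$.
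\end{abstract}

\maketitle

\section{Introduction}

Artin's theorem \cite{Art68} suggests that a formal equivalence between real-analytic submanifolds of $\C^N$ should agree, to any given order, with a biholomorphic one. This is true at a general point \cite{BRZ01} and at minimal points of CR submanifolds \cite{BMR02}. In the latter case the formal equivalence itself converges if the submanifolds are holomorphically nondegenerate. In positive codimension, Suny\'e \cite{Sun10} proved approximation for smooth CR mappings on a dense open subset of a somewhere minimal source. Lamel and Mir \cite{LM18} proved convergence at minimal points when the target contains no complex curve.

At the remaining points approximation can fail. Moser and Webster \cite{MW83} showed this at CR singular points, and Kossovskiy and Shafikov \cite{KS16a} for nonminimal hypersurfaces. For nonminimal hypersurfaces of $\C^2$, sufficient conditions for convergence are given in \cite{JL13,EKL20}, and formal equivalences are realized by smooth CR mappings \cite{KLS22}. To our knowledge no necessary and sufficient condition was known, even in $\C^2$. We give one in every dimension.

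Let $M\subset \C^N$, $N\ge2$, be a real-analytic hypersurface that is not minimal at $p$. Take normal coordinates $(z,w)\in\C^{N-1}\times\C$ centered at $p$, so that $\{w=0\}\subset M$. A \emph{sectorial infinitesimal automorphism} is a holomorphic vector field $Y$ on a set
\begin{equation}\label{e:sector}
\{|z|<\epsilon,\ 0<|w|<\epsilon,\ |\arg w|<\epsilon\}
\end{equation}
whose real part is tangent to $M$. If $M$ is holomorphically nondegenerate, we shall see that these fields continue analytically along all paths in a neighborhood of $p$ that avoid $\{w=0\}$. We say that $Y$ has \emph{moderate growth} if it is bounded by a power of $1/|w|$ when $w\to0$ with bounded argument, uniformly for small $z$.

\begin{Thm}\label{t:hyp}
Let $M\subset\C^N$, $N\geq 2$, be a holomorphically nondegenerate real-analytic hypersurface that is not minimal at $p$. The following are equivalent.
\begin{enumerate}
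\item[(i)] Every formal equivalence from $(M,p)$ to a germ of a real-analytic hypersurface converges.
\item[(ii)] Every such formal equivalence agrees to any prescribed order with a biholomorphic equivalence between the same germs.
\item[(iii)] Every sectorial infinitesimal automorphism of $M$ at $p$ has moderate growth.
\end{enumerate}
\end{Thm}

Condition (iii) is linear and involves $M$ alone. It fails, for instance, for $2\operatorname{Im}w=|w|^2\log(1+|z|^2)$ in $\C^2$, which admits the field $e^{i/w}\partial_z+izw^2e^{-i/w}\partial_w$. Whenever it fails, either $M$ has a divergent formal automorphism, or some real-analytic hypersurface is formally but not biholomorphically equivalent to $M$.

Now let $M$ be a real-analytic submanifold of any codimension, not necessarily CR at $p$, with complexification $\cM$. Call $M$ \emph{admissible} if it is generic, minimal and finitely nondegenerate at points arbitrarily close to $p$. The complexified infinitesimal automorphisms at general such points continue along all paths in $\cM$ avoiding a complex hypersurface $V$ (Lemma \ref{l:conn}). We call $M$ \emph{tame} at $p$ if $V$ can be chosen with the following property. Along every holomorphic disc $\gamma(t)$ centered at $(p,\bar p)$ and not contained in $V$, these fields and each of their derivatives are bounded by a power of $1/|t|$ when $t\to0$ with bounded argument.

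\begin{Thm}\label{t:gen}
If a real-analytic submanifold $M\subset\C^N$ is admissible and tame at $p$, then every formal equivalence from $(M,p)$ to a germ of a real-analytic submanifold converges.
\end{Thm}

Let $\Sigma\subset\cM$ be the complexified nonminimal locus, defined in Section \ref{s:prelim}.

\begin{Cor}\label{c:three}
The conclusion of Theorem \ref{t:gen} holds for an admissible $M$ in each of the following cases:
\begin{enumerate}
\item[(a)] $M$ has no nonzero infinitesimal automorphism at its general points;
\item[(b)] $M$ is real-algebraic;
\item[(c)] $\Sigma$ has codimension at least $2$ in $\cM$.
\end{enumerate}
\end{Cor}

Case (b) was proved in \cite{KLS22} for two real-algebraic hypersurfaces of $\C^2$. If $M$ is generic and minimal at $p$, then $\Sigma$ is empty, so (c) extends the convergence theorem of \cite{BMR02} for equivalences. It also shows that the Moser--Webster divergence is absent from generic codimension two singularities in higher dimension. Earlier results at such points concern special models; see \cite{HY09} and the survey \cite{GS26}.

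\begin{Cor}\label{c:sing}
Let $n\ge2$. There is a dense open set of complex-valued quadratic forms $q(z,\bar z)$ on $\C^n$ such that every formal equivalence at $0$ from a real-analytic submanifold $\{w=q(z,\bar z)+O(3)\}\subset\C^{n+1}$ to another real-analytic submanifold converges.
\end{Cor}

We do not claim that tameness is necessary in Theorem \ref{t:gen}, and nowhere minimal submanifolds are not treated.

The proofs in \cite{Dam01,Sun10} use the smallest complex analytic set containing the graph of a mapping. We do the same for all jets of a formal equivalence along a curve, and show that the tangent space of the resulting set consists of infinitesimal automorphisms. Convergence then follows from a version for systems of Malgrange's Fuchsian criterion \cite{Mal89}. Divergent equivalences are built by the sectorial gluing used for moduli of dynamical systems \cite{Mal82}. The relevance of singular differential equations and sectorial automorphisms to nonminimal hypersurfaces was discovered in \cite{KS16a,KS16b,KL16}.

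Section \ref{s:prelim} contains definitions and two lemmas. In Section \ref{s:prop} we attach a differential module to a finite set of curves and relate it to convergence. Section \ref{s:gen} proves Theorem \ref{t:gen} and its corollaries, and Section \ref{s:hyp} proves Theorem \ref{t:hyp}.

\section{Preliminaries}\label{s:prelim}

Our reference for CR geometry is \cite{BERbook}. We take $p=0$ and write $M=\{\rho(Z,\bar Z)=0\}$ and $\cM=\{\rho(Z,\zeta)=0\}$. A point $q\in M$ is identified with $(q,\bar q)\in\cM$. Let $\pi_1=Z$ and $\pi_2=\zeta$ be the projections of $\cM$, and let $x$ be local coordinates on $\cM$. We put $\bar f(\zeta)=\overline{f(\bar\zeta)}$. A \emph{formal equivalence} from $M$ to $\{\rho'=0\}$ is an invertible formal map $H$ with $H(0)=0$ and
\begin{equation}\label{e:map}
\rho'(H(Z),\bar H(\zeta))=a(Z,\zeta)\rho(Z,\zeta)
\end{equation}
for an invertible formal matrix $a$.

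A holomorphic vector field $L$ on $\cM$ is \emph{vertical} if $LZ=0$ or $L\zeta=0$. We let $\Sigma$ be the analytic set where the vertical fields and their iterated brackets do not span $T\cM$. At a point where $M$ is generic, it is minimal if and only if the point is not in $\Sigma$. It is finitely nondegenerate there if the vectors $L_1\cdots L_k\rho_{i,Z}$, with $k\geq0$ and $L_jZ=0$, span $\C^N$. An admissible $M$ has all these properties outside a proper real-analytic subset. Holomorphically nondegenerate hypersurfaces are admissible.

A \emph{symmetry} is a pair of holomorphic vector fields $(Y(Z),\Yt(\zeta))$ such that
\begin{equation}\label{e:sym}
\rho_Z(Z,\zeta)\,Y(Z)+\rho_\zeta(Z,\zeta)\,\Yt(\zeta)=0\quad\text{on }\cM .
\end{equation}
Formal symmetries are defined in the same way. At a point of $M$, the antilinear involution $(Y,\Yt)^*=(\overline{\Yt},\overline Y)$ acts on symmetries. Its fixed points are the infinitesimal automorphisms, which therefore span the symmetries over $\C$.

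Let $\K$ and $\Kh$ be the fields of convergent and formal Laurent series in $t$. A finite-dimensional differential module $(E,\nabla)$ over either field is \emph{regular} if it contains a lattice stable under $t\nabla$. We use the following known facts.
\begin{enumerate}
\item[(A)] If a real-analytic generic submanifold is minimal and finitely nondegenerate at $q$, its formal automorphisms at $q$ are determined by a jet of fixed order \cite{BER99}.
\item[(B)] A formal power series that converges on each line of a nonempty open set of lines through $0$ is convergent (apply Baire's theorem to its homogeneous parts). If $g$ is a holomorphic germ of generic rank $N$ into $(\C^N,0)$ and $f\circ g$ converges, then the formal series $f$ converges \cite{EH77}.
\item[(C)] Submodules of regular modules are regular. A module $E$ over $\K$ is regular if and only if $E\otimes\Kh$ is, and if and only if its horizontal sections have moderate growth on sectors \cite[Chapters 3, 5]{PS03}.
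\item[(D)] If $f$ is holomorphic at $0$, every solution $\xi\in(t\C[[t]])^s$ of $t\xi'=f(t,\xi)$ converges (Briot--Bouquet; see \cite[Chapter V]{HS99}).
\end{enumerate}

Let $\mathcal R$ be the field of meromorphic germs on $(\cM,0)$.

\begin{Lem}\label{l:conn}
Let $M$ be admissible. There are a list $\phi$ of $r\ge 0$ derivatives of components of $\Yt$, and a list $\psi$ of $r$ derivatives of components of $Y$, such that identities
\begin{equation}\label{e:conn}
d\phi=A\phi,\qquad (Y,\Yt)=B\phi,\qquad \psi=G\phi
\end{equation}
follow from \eqref{e:sym} by differentiation and linear algebra over $\mathcal R$. The matrices $A$, $B$, $G^{\pm1}$ are meromorphic, and algebraic if $M$ is real-algebraic. Outside a hypersurface $V\subset\cM$ they are holomorphic, $\pi_1$ and $\pi_2$ are submersions, and local symmetries correspond bijectively to local solutions of the integrable system $d\phi=A\phi$.
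\end{Lem}

\begin{proof}
Regard the derivatives $\partial^\alpha Y_j$, $\partial^\alpha\Yt_j$ as a basis of an $\mathcal R$-vector space, on which the $\partial/\partial x_i$ act by the chain rule. Let $\mathcal N$ be its quotient by the left sides of \eqref{e:sym} and all their derivatives. These countably many linear equations have coefficients holomorphic on one neighborhood of $0$.

Since $M$ is maximally totally real in $\cM$, Baire's theorem gives a point $q\in M$ at which (A) applies and no nonzero minor of this system vanishes. Derivatives that are independent in $\mathcal N$ are then independent modulo the equations evaluated at $q$. The solutions of the evaluated equations are the formal symmetries at $q$. They form a finite-dimensional space, because by (A) a formal infinitesimal automorphism vanishing to high order has trivial flow. Hence $r=\dim\mathcal N$ is finite.

Apply to \eqref{e:sym} fields $L$ with $LZ=0$. By finite nondegeneracy, $Y$ is in $\mathcal N$ a combination of derivatives of $\Yt$. So is every derivative of $Y$, since the $\partial/\partial Z_i$ lift to meromorphic fields on $\cM$. Thus $\mathcal N$ has a basis $\phi$ made of derivatives of $\Yt$, and likewise a basis $\psi$ made of derivatives of $Y$. This gives \eqref{e:conn}. The system $d\phi=A\phi$ is integrable because the $\partial/\partial x_i$ commute on $\mathcal N$.

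Conversely, a solution of $d\phi=A\phi$ assigns functions to the elements of $\mathcal N$, compatibly with differentiation. The functions assigned to $Y$ and $\Yt$ are constant on the fibers of $\pi_1$ and $\pi_2$ respectively, satisfy \eqref{e:sym}, and have the derivatives prescribed by $\phi$. Only finitely many meromorphic coefficients are involved in this verification. We take $V$ to contain their poles and the critical sets of $\pi_1,\pi_2$.
\end{proof}

Thus $M$ is tame if and only if, after enlarging $V$, the system $d\phi=A\phi$ is regular on every disc centered at $0$ and not contained in $V$.

The second lemma concerns formal series in one variable. Let $y\in(t\C[[t]])^n$. Let $\F\subset\Kh$ be a field, stable under $d/dt$, that contains $f(t,y)$ for every convergent power series $f$. A derivation $\delta\colon\F\to\Kh$ is \emph{analytic} if
\[
\delta f(t,y)=f_y(t,y)\,\delta y\quad\text{for every convergent }f .
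\]
In particular $\delta$ vanishes on $\K$. The analytic derivations form a $\Kh$-vector space $T$. By the chain rule, $T$ is a differential module for
\[
\nabla\delta=\tfrac{d}{dt}\circ\delta-\delta\circ\tfrac{d}{dt}.
\]

\begin{Lem}\label{l:ode}
If $T$ is finite-dimensional and regular, then $y$ converges.
\end{Lem}

\begin{proof}
Let $\F_0$ be the field generated by the series $f(t,y)$, and let $\mathfrak p$ be the ideal of convergent $f$ with $f(t,y)=0$. Analytic derivations of $\F_0$ correspond to vectors $\delta y\in\Kh^n$ annihilated by $f_y(t,y)$ for all $f\in\mathfrak p$. Choose a nonzero minor of maximal size in this linear system. It splits $y=(y^\flat,y^\sharp)$ so that $\delta y^\flat$ is free and determines $\delta y^\sharp$. A derivation of $\F_0$ extends uniquely to $\F$ with arbitrarily prescribed values on a transcendence basis $\tau$ of $\F/\F_0$. Hence $\tau$ is finite, and we may assume its entries lie in $t\C[[t]]$. With $u=(y^\flat,\tau)$, the map $\delta\mapsto\delta u$ is an isomorphism $T\to\Kh^s$.

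Put $\theta=t\,d/dt$ and $v=(\theta u,y^\sharp)$. Take the elements of $\mathfrak p$ in the chosen minor, together with the minimal polynomials of the entries of $\theta u$ over $\F_0(\tau)$, with denominators cleared. They form a convergent system
\[
g(t,u,v)=0
\]
whose Jacobian $g_v$ along $(u,v)$ is square and invertible over $\Kh$. For $\delta\in T$ we have $\delta v=S\,\delta u$, where $S=-g_v^{-1}g_u$. Let a subscript $1$ denote the block corresponding to $\theta u$. Then $t\nabla$ acts on $\Kh^s$ as $\theta-S_1$. By regularity there is $P\in GL_s(\Kh)$ such that $P^{-1}(S_1P-\theta P)$ has no pole. Truncating $P$ at high order does not change the lattice $P\,\C[[t]]^s$, so we may assume that $P$ is convergent.

Let $b\geq 0$ bound the orders of the poles of $g_v^{-1}$, $P$ and $P^{-1}$, and let $k$ be large. Let $u^0,v^0$ be the Taylor polynomials of $u,v$ of degree $2k$, and let $S^0$ be $-g_v^{-1}g_u$ evaluated at $(t,u^0,v^0)$. This is a convergent matrix with a pole of order at most $b$, and $S^0-S=O(t^{2k+1-2b})$. Write
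\[
u=u^0+t^kP\xi,\qquad v=v^0+t^{k-2b}\eta ,
\]
where $\xi$ and $\eta$ are formal series vanishing at $0$. Expand $g$ at $(t,u^0,v^0)$. The constant term is divisible by $t^{2k+1}$, and the quadratic remainder by $t^{2k-4b}$. Multiplying by $t^{2b-k}g_v(t,u^0,v^0)^{-1}$, we obtain
\[
\eta=t^{2b}S^0P\xi+t^{k-3b}R(t,\xi,\eta)
\]
with $R$ convergent. By the implicit function theorem,
\begin{equation}\label{e:v}
v=v^0+t^kS^0P\xi+t^{2k-5b}R'(t,\xi)
\end{equation}
with $R'$ convergent. Since $\theta u=v_1$ and $\theta u^0=v^0_1$, this gives
\[
\theta\xi=\bigl(P^{-1}(S_1^0P-\theta P)-k\bigr)\xi+t^{k-5b}P^{-1}R'_1(t,\xi).
\]
For large $k$ the right side is holomorphic in $(t,\xi)$. By (D), $\xi$ converges. Hence $u$ converges, and so does $v$ by \eqref{e:v}.
\end{proof}

\section{Properties of $E_\cC$}\label{s:prop}

In this section $M$ is admissible. A \emph{configuration} $\cC$ consists of finitely many convergent curves $Z_i(t)$ and $\zeta_j(t)$ in $\C^N$, vanishing at $t=0$, and of a set of \emph{links}. A link is a pair $(i,j)$ for which the curve $\gamma_{ij}=(Z_i,\zeta_j)$ lies in $\cM$. Let $E_\cC$ be the $\K$-vector space of families
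\[
Y_i\in\K[[Z-Z_i(t)]]^N,\qquad \Yt_j\in\K[[\zeta-\zeta_j(t)]]^N
\]
such that $(Y_i,\Yt_j)$ satisfies \eqref{e:sym} in $\K[[x-\gamma_{ij}(t)]]$ for every link.

Let $\nabla$ be differentiation in $t$ with $Z$ and $\zeta$ fixed:
\[
\nabla\sum_\alpha c_\alpha\,(Z-Z_i)^\alpha=\sum_\alpha c_\alpha'\,(Z-Z_i)^\alpha-Z_i'\cdot\partial_Z\sum_\alpha c_\alpha\,(Z-Z_i)^\alpha .
\]
It annihilates the Taylor expansion of any series that does not depend on $t$. Hence it preserves $E_\cC$.

Each equation defining $E_\cC$ is $\K$-linear and involves finitely many Taylor coefficients. So $E_\cC$ is the dual of the space spanned by these coefficients modulo the equations. In particular, if $E_\cC$ is finite-dimensional, the solutions with coefficients in any field $\K'\supset\K$ form the space $E_\cC\otimes\K'$.

\begin{Lem}\label{l:dim}
Let $\cC$ consist of two linked curves $\gamma=(Z_0,\zeta_0)$. Then $\dim E_\cC\le r$. If $\gamma\not\subset V$, then $E_\cC$ embeds in the differential module $(\K^r,d/dt-\gamma^*A)$.
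\end{Lem}

\begin{proof}
Taylor expansion embeds $\mathcal R$ in the fraction field of $\K[[x-\gamma(t)]]$, whose field of constants for the $\partial/\partial x_i$ is $\K$. An element of $E_\cC$ satisfies \eqref{e:conn} in this field. It is determined by its $\phi$, because $\pi_1$ and $\pi_2$ have generic rank $N$. Solutions of $d\phi=A\phi$ that are independent over the constants are independent over the field, so $\dim E_\cC\le r$.

If $\gamma\not\subset V$, the entries of $A$ lie in $\K[[x-\gamma(t)]]$. Then $\phi$ is determined by its constant term $\phi_0\in\K^r$, and the constant term of $\nabla\phi$ is $\phi_0'-(\gamma^*A)\phi_0$.
\end{proof}

The same argument gives finite jet determination, which for hypersurfaces is due to Juhlin \cite{Juh09}.

\begin{Lem}\label{l:jet}
There is an integer $k$ such that two formal equivalences from $M$ to the same submanifold are equal if their $k$-jets are equal.
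\end{Lem}

\begin{proof}
Using $\C[[x]]$ in the preceding proof, we see that the formal symmetries at $0$ form a finite-dimensional space. So for large $k$ none of them has zero $k$-jet, except $0$. If a formal automorphism $\Psi$ of $M$ has the $k$-jet of the identity, the logarithm of $(\Psi,\bar\Psi)$ is a formal symmetry with zero $k$-jet. Hence $\Psi=\id$.
\end{proof}

\begin{Pro}\label{p:main}
Let $H$ be a formal equivalence from $M$ to a real-analytic submanifold. If $E_\cC$ is finite-dimensional and regular, then every series $H(Z_i(t))$ converges.
\end{Pro}

\begin{proof}
Let $H_i$ and $\bar H_j$ be the Taylor expansions of $H$ along $Z_i$ and of $\bar H$ along $\zeta_j$. Their coefficients lie in $\C[[t]]$. Let $y$ be the list of their constant terms. Let $\F$ be generated by all their coefficients and by the series $f(t,y)$ with $f$ convergent. This field is stable under $d/dt$.

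Apply an analytic derivation $\delta\in T$ coefficient by coefficient, and put
\[
Y_i=(\partial_ZH_i)^{-1}\,\delta H_i,\qquad \Yt_j=(\partial_\zeta\bar H_j)^{-1}\,\delta\bar H_j .
\]
For each link we have $\rho'(H_i,\bar H_j)=0$ on $\cM$. Every Taylor coefficient of this identity is a polynomial in the coefficients of $H_i,\bar H_j$, with coefficients of the form $f(t,y)$. So $\delta$ obeys the chain rule on it:
\[
\rho'_Z(H_i,\bar H_j)\,\delta H_i+\rho'_\zeta(H_i,\bar H_j)\,\delta\bar H_j=0\quad\text{on }\cM .
\]
By \eqref{e:map}, we have $\rho'_Z(H,\bar H)\,\partial_ZH=a\rho_Z$ and $\rho'_\zeta(H,\bar H)\,\partial_\zeta\bar H=a\rho_\zeta$ on $\cM$. Hence $(Y_i,\Yt_j)$ satisfies \eqref{e:sym}.

We have defined a $\Kh$-linear map $T\to E_\cC\otimes\Kh$. It is injective, since $\delta$ is determined by its values on the coefficients of the $H_i$ and $\bar H_j$. From $\nabla H_i=0$ we get $\nabla(\delta H_i)=(\nabla\delta)H_i$ and $\nabla\partial_ZH_i=0$, and similarly for $\bar H_j$. So the map commutes with $\nabla$. By (C), $T$ is finite-dimensional and regular, and Lemma \ref{l:ode} applies.
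\end{proof}

\section{Proof of Theorem \ref{t:gen} and its corollaries}\label{s:gen}

\begin{proof}[Proof of Theorem \ref{t:gen}]
Let $\gamma$ be a line through $0$ in the coordinates $x$, not tangent to $V$. Let $\cC$ consist of the linked curves $\pi_1\circ\gamma$ and $\pi_2\circ\gamma$. By tameness and Lemma \ref{l:dim}, $E_\cC$ is finite-dimensional and regular. By Proposition \ref{p:main}, $H\circ\pi_1$ converges on $\gamma$. These lines form a nonempty open set and $\pi_1$ has generic rank $N$, so $H$ converges by (B).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:three}]
We check that $M$ is tame. In case (a) we have $r=0$. For the other cases, note that $\phi$ is constant on the fibers of $\pi_2$ and that $\psi=G\phi$ is constant on the fibers of $\pi_1$.

(b) We follow the Segre set method of \cite{BER96}. Fix a minimal point $x_0\in M\setminus V$. Consider chains $x_0,x_1,\dots,x_k$ near $x_0$ whose consecutive points lie alternately in a fiber of $\pi_1$ and in a fiber of $\pi_2$. For any symmetry, $\phi(x_k)$ is obtained from $\phi(x_0)$ by a product of matrices $G(x_j)^{\pm1}$. It is therefore an algebraic function of the chain. By minimality, for large $k$ the algebraic map from chains to their endpoints $x_k\in\cM$ is a submersion somewhere \cite[Chapter X]{BERbook}. Composing with a local algebraic section shows that $\phi$ is algebraic. Add to $V$ the zeros of the leading coefficients of polynomial equations for the entries of a fundamental matrix. Then $\phi$ has moderate growth on every disc not contained in $V$.

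(c) Let $W$ be an irreducible component of $V$. If all vertical fields were tangent to $W$, so would be their brackets, and $W$ would lie in $\Sigma$. So some vertical field $L$ is transversal to $W$ at its general points. If $L\zeta=0$, then $L\phi=0$, so $\phi$ extends holomorphically across $W$ in a flow box of $L$. If $LZ=0$, the same holds for $\psi$, and $\phi=G^{-1}\psi$ extends meromorphically.

Thus the solutions continue meromorphically along all paths in a ball that avoid an analytic set of codimension at least $2$. The complement of this set is simply connected. By Levi's extension theorem the solutions are meromorphic near $0$, so $M$ is tame.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:sing}]
Write $M=\{w=h(z,\bar z)\}$ with $h=q+O(3)$, and use $(z,\chi)$ as coordinates on $\cM$, where $\chi$ complexifies $\bar z$. The fields $L_{ij}=h_{\chi_i}\partial_{\chi_j}-h_{\chi_j}\partial_{\chi_i}$ and their conjugates $\bar L_{ij}$ are vertical and vanish at $0$. The linear parts of their brackets depend only on $q$. Hence so do the terms of degree $2n$ in the $2n\times2n$ minors formed from these brackets. If these forms have no common factor, then neither do the minors, and $\Sigma$ has codimension at least $2$. If in addition the terms of degree $n$ in
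\[
D=\det(\bar h_z,L_{12}\bar h_z,\dots,L_{1n}\bar h_z),\qquad \bar h=\bar h(\chi,z),
\]
do not vanish, then $M$ is admissible. For a fixed finite set of brackets, both conditions are real Zariski open in $q$. So it suffices to find one $q$ satisfying them.

Take $q=\sum\lambda_jz_j\chi_j$ with $\lambda_i\bar\lambda_j\notin\R$ for $i\ne j$, and $h=q$. Then $D$ is a nonzero multiple of $z_1^{n-2}q$. Moreover
\[
L_{ij}=\lambda_iz_i\partial_{\chi_j}-\lambda_jz_j\partial_{\chi_i},\qquad
\bar L_{ij}=\bar\lambda_i\chi_i\partial_{z_j}-\bar\lambda_j\chi_j\partial_{z_i}.
\]
The two summands of each field are eigenvectors of $\operatorname{ad}[L_{ij},\bar L_{ij}]$. Up to a common nonzero factor, their eigenvalues are the distinct numbers $\lambda_i\bar\lambda_j$ and $\lambda_j\bar\lambda_i$. So the Lie algebra generated contains $\mathfrak{sl}_2$ acting on each plane $(z_i,\chi_j)$ with $i\neq j$. It spans the tangent space outside the subspaces $\{z_i=\chi_j=0\}$, which have codimension $2$.
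\end{proof}

\section{Proof of Theorem \ref{t:hyp}}\label{s:hyp}

Conditions (i) and (ii) are equivalent by Lemma \ref{l:jet}. Write $Z=(z,w)$ and $\zeta=(\chi,\omega)$. In normal coordinates $\cM$ is given by $w=Q(z,\chi,\omega)$, or equivalently by $\omega=\bar Q(\chi,z,w)$, where
\[
Q(z,0,\omega)=Q(0,\chi,\omega)=\omega,\qquad Q(z,\chi,0)=0 .
\]
In particular $w/\omega$ is holomorphic on $\cM$ and equal to $1$ at $0$. A \emph{sectorial symmetry} is a symmetry whose two components are defined on a set \eqref{e:sector}. The sectorial infinitesimal automorphisms span these over $\C$.

Expand $\bar Q=\sum\bar Q_\alpha(Z)\chi^\alpha$. By holomorphic nondegeneracy, some $N$ of the functions $\bar Q_\alpha$ have a Jacobian $\Delta\not\equiv0$ \cite[Chapter XI]{BERbook}. Write \eqref{e:sym} for $\rho=\omega-\bar Q$ in the coordinates $(Z,\chi)$, and take the corresponding coefficients in $\chi$. Cramer's rule gives
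\begin{equation}\label{e:refl}
\Delta(Z)\,Y(Z)=\sum_{|\beta|\le\ell}C_\beta(Z)\,\partial^\beta\Yt(0,w)
\end{equation}
with holomorphic matrices $C_\beta$. A mirror identity expresses $\Yt$ in terms of $Y$.

A symmetry may have poles along $\Delta=0$. The next lemma selects those that do not, and proves that (iii) implies (i).

\begin{Lem}\label{l:sect}
There are an integer $e\ge1$, a linear system $c'=\Omega(t)c$ over $\K$, and matrices $U$, $\widetilde U$ over $\C\{z,t\}[1/t]$ and $\C\{\chi,t\}[1/t]$, such that
\begin{equation}\label{e:par}
Y(z,t^e)=U(z,t)c(t),\qquad \Yt(\chi,t^e)=\widetilde U(\chi,t)c(t)
\end{equation}
is a bijection between its solutions and the sectorial symmetries. The system is regular if and only if {\rm (iii)} holds, and in that case {\rm (i)} holds.
\end{Lem}

\begin{proof}
Consider configurations of the following kind. They contain the linked curves $Z_0=\zeta_0=(0,t^e)$, some curves $Z_i=(z_i(t),t^e)$ linked to $\zeta_0$, and some curves $\zeta_j=(\chi_j(t),t^e)$ linked to $Z_0$. By \eqref{e:refl} and its mirror, an element of $E_\cC$ is determined by $(Y_0,\Yt_0)$. So $\dim E_\cC\le r$ by Lemma \ref{l:dim}.

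Choose $e$ and $\cC$ so that this dimension is minimal. Replacing $t$ by a power of $t$ is a field extension and does not change the dimension. Hence, after any such replacement, adding a curve of the above kind does not change $E_\cC$.

Take an element of $E_\cC$. Setting $w=t^e$ in \eqref{e:refl} shows that $Y_0|_{w=t^e}$ is the Taylor expansion of a meromorphic germ $m(z,t)$. We claim that $m$ has no pole outside $\{t=0\}$. Otherwise, after replacing $t$ by a power, the polar set contains a curve $z=z_*(t)$. Adding this curve to $\cC$, we find that $m$ has an expansion in $\K[[z-z_*(t)]]$. This ring is the completion of the localization of $\C\{z,t\}$ at the prime ideal $(z-z_*(t))$. By faithful flatness $m$ lies in that localization, so the curve is not in its polar set. This proves the claim. The same argument applies to $\Yt_0$.

Choose a basis of $E_\cC$ and write $\nabla=d/dt-\Omega$ in it. Let $U$ and $\widetilde U$ have as columns the germs just obtained from the basis vectors. If $c'=\Omega c$, the corresponding element is horizontal. So its components $Y_0,\Yt_0$ are the Taylor expansions of the fields \eqref{e:par}, which therefore satisfy \eqref{e:sym}. Conversely, the Taylor expansions of a sectorial symmetry along the curves of $\cC$, for small $t>0$, form a horizontal element of $E_\cC\otimes\K'$. Here $\K'$ is the field of germs at $0$ of functions meromorphic near the positive real axis. This proves the bijection.

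Formula \eqref{e:par} gives the analytic continuation announced in the introduction. The entries of $c$ are $\K$-linear combinations of finitely many derivatives of $Y$ and $\Yt$ at $(0,t^e)$. By \eqref{e:par} and Cauchy's estimates, $c$ has moderate growth if and only if $(Y,\Yt)$ does. So regularity is equivalent to (iii).

Suppose finally that $E_\cC$ is regular. For any $a\in\C^{N-1}$ we may add the curve $(at^e,t^e)$ without changing $E_\cC$. By Proposition \ref{p:main}, a formal equivalence converges on every line $z=aw$. By (B) it converges.
\end{proof}

It remains to construct a divergent formal equivalence when the system of Lemma \ref{l:sect} is not regular. Let $\kappa>0$ be the largest degree in $1/w$ of the exponents in its formal fundamental matrix, and put $\sigma=\pi/(2\kappa)$. We work on the Riemann surface of $\log w$. Call a holomorphic function \emph{small} on an interval of arguments if, on each compact subinterval, it is $O(\exp(-c|w|^{-\kappa}))$ for some $c>0$, uniformly for $z$ near $0$. We use three classical facts.
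\begin{enumerate}
\item[(E)] On every open sector of opening $2\sigma$ there is a fundamental matrix asymptotic to the formal one. This follows from multisummability \cite[Chapter 7]{PS03}.
\item[(F)] Bounded holomorphic functions on sectors covering a punctured disc, with small differences, have a common Gevrey asymptotic expansion of order $1/\kappa$. If this expansion is zero, they are small. This is the Ramis--Sibuya theorem \cite[Chapter XI]{HS99}; it holds uniformly in parameters.
\item[(G)] A function that is small on an interval of length greater than $2\sigma$ vanishes (Watson's lemma).
\end{enumerate}

\begin{proof}[Proof that {\rm (i)} implies {\rm (iii)}]
Suppose that (iii) fails. By (E) and \eqref{e:par}, there is a nonzero symmetry $(Y,\Yt)$ that is small on an interval $I=(\vartheta-\sigma,\vartheta+\sigma)$. By the mirror of \eqref{e:refl}, $Y\neq0$. Using deck transformations, the involution $*$ and the change $w\mapsto-w$, we may assume $0\le\vartheta\le\pi/2$. If $\vartheta=0$, then $*$ preserves the symmetries that are small on $I$, and we choose ours with $(Y,\Yt)^*=-(Y,\Yt)$.

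The time-one maps $\Phi=\exp Y$ and $\widetilde\Phi=\exp\Yt$ differ from the identity by small terms on $I$, and $(\Phi,\widetilde\Phi)$ preserves $\cM$. Let $\Phi^*$ be the conjugate of $\widetilde\Phi$. It is defined on $-I$, and $(\Phi^*,\bar\Phi)$ preserves $\cM$. Fix $\alpha$ and $\epsilon>0$ with $[\alpha-4\epsilon,\alpha+4\epsilon]\subset I\cap(0,\pi)$. We shrink neighborhoods of $0$ without further mention.

\smallskip
\emph{Step 1: gluing.} In this step and the next, arguments are taken in $[-\pi,\pi]$. Let $\beta$ be a smooth function equal to $1$ within $2\epsilon$ of $\alpha$ and supported within $3\epsilon$ of $\alpha$. The map
\[
\Psi=\id+\beta(\arg w)(\Phi-\id)+\beta(-\arg w)(\Phi^*-\id)
\]
is a smooth diffeomorphism near $0$, equal to the identity to infinite order along $w=0$. It is holomorphic where $\arg w$ is within $2\epsilon$ of $\pm\alpha$.

Let $J_0$ be the standard complex structure. Define $J=\Psi_*J_0$ for $|\arg w|\le\alpha$ and $J=J_0$ elsewhere. Then $J$ is smooth and integrable, and equals $J_0$ to infinite order along $w=0$. The Newlander--Nirenberg theorem gives a smooth $J$-holomorphic chart $F_1$ at $0$. Its Taylor expansion along $w=0$ is a power series in $w$ with coefficients holomorphic in $z$. Composing with a biholomorphism, we may assume $F_1=\id+O(|w|^2)$.

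Put $F_0=F_1\circ\Psi$. The maps $F_0$ and $F_1$ have the same Taylor series $H\in\C[[Z]]^N$ at $0$. The map $F_0$ is holomorphic for $|\arg w|<\alpha+\epsilon$, and $F_1$ is holomorphic for $|\arg w|>\alpha-\epsilon$. Moreover
\begin{equation}\label{e:jump}
F_0=F_1\circ\Phi\ \text{ near }\arg w=\alpha,\qquad F_0=F_1\circ\Phi^*\ \text{ near }\arg w=-\alpha .
\end{equation}

\smallskip
\emph{Step 2: $H(M)$ is real-analytic.} For $j=0,1$, the smooth manifold $(F_j,\bar F_j)(\cM)$ is a graph $w=Q_j(z,\chi,\omega)$. Near $0$, the ratio $w/\omega$ on $\cM$ is close to $1$, and the $F_j$ change arguments arbitrarily little. So $Q_0$ is holomorphic for $|\arg\omega|<\alpha+\epsilon/2$, and $Q_1$ is holomorphic for $|\arg\omega|>\alpha-\epsilon/2$.

By \eqref{e:jump} and its conjugate, $(F_0,\bar F_0)$ equals $(F_1,\bar F_1)\circ(\Phi,\widetilde\Phi)$ near the direction $\alpha$, and $(F_1,\bar F_1)\circ(\Phi^*,\bar\Phi)$ near $-\alpha$. Since these pairs preserve $\cM$, we have $Q_0=Q_1$ on both overlaps. They glue to a bounded holomorphic function on $\{\omega\ne0\}$, which extends to a holomorphic function $Q'$ near $0$.

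The Taylor series of $Q'$ is that of the $Q_j$. Hence $(H,\bar H)$ maps $\cM$ formally onto $\{w=Q'\}$. This manifold is therefore invariant under $(Z,\zeta)\mapsto(\bar\zeta,\bar Z)$, so it is the complexification of a real-analytic hypersurface $M'$. Thus $H$ is a formal equivalence from $M$ to $M'$.

\smallskip
\emph{Step 3: $H$ diverges.} Suppose that $H$ converges, and replace $F_j$ by $H^{-1}\circ F_j$. The relations \eqref{e:jump} still hold. The maps $F_j-\id$ now have zero expansion along $w=0$, and their differences are small by \eqref{e:jump}. By (F) they are small.

Let $(a_0,b_0)\supset[-\alpha,\alpha]$ and $(a_1,b_1)\supset[\alpha,2\pi-\alpha]$ be the largest intervals to which $F_0-\id$ and $F_1-\id$ continue as small functions. The relations \eqref{e:jump} continue one map by means of the other, as long as $\Phi$ or $\Phi^*$ stays close to the identity. They give
\begin{align*}
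a_1&\le\max(a_0,\vartheta-\sigma), & a_0&\le\max(a_1-2\pi,-\vartheta-\sigma),\\
b_0&\ge\min(b_1,\vartheta+\sigma), & b_1&\ge\min(b_0+2\pi,2\pi-\vartheta+\sigma).
\end{align*}
If $a_1>\vartheta-\sigma$, the first line gives $a_1\le a_0<a_1$, which is absurd. So $a_1\le\vartheta-\sigma$, and then $a_0\le-\vartheta-\sigma$. In the same way $b_0\ge\vartheta+\sigma$ and $b_1\ge2\pi-\vartheta+\sigma$. Therefore
\[
b_1-a_1\ge2\sigma+2\pi-2\vartheta>2\sigma,\qquad b_0-a_0\ge2\sigma+2\vartheta .
\]
By (G), $F_1=\id$. If $\vartheta>0$, then also $F_0=\id$, so $\Phi=\id$. If $\vartheta=0$, then $F_0=\Phi$ near $\alpha$ and $F_0=\Phi^*=\Phi^{-1}$ near $-\alpha$. Since $[-\alpha,\alpha]\subset I$ in this case, we get $\Phi^2=\id$.

In both cases $\exp(2Y)=\id$. But $Y$ and its derivatives are small, so
\[
\exp(2Y)(Z)-Z=2Y(Z)+o(|Y(Z)|)
\]
as $w\to0$ in a closed subsector of $I$. This forces $Y=0$, a contradiction. Hence $H$ diverges and (i) fails.
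\end{proof}

\begin{thebibliography}{BER99b}

\bibitem[Art68]{Art68} M. Artin, \emph{On the solutions of analytic equations}, Invent. Math. 5 (1968), 277--291.

\bibitem[BER96]{BER96} M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, \emph{Algebraicity of holomorphic mappings between real algebraic sets in $\C^n$}, Acta Math. 177 (1996), 225--273.

\bibitem[BER99a]{BERbook} M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, \emph{Real submanifolds in complex space and their mappings}, Princeton University Press, 1999.

\bibitem[BER99b]{BER99} M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, \emph{Rational dependence of smooth and analytic CR mappings on their jets}, Math. Ann. 315 (1999), 205--249.

\bibitem[BMR02]{BMR02} M. S. Baouendi, N. Mir, L. P. Rothschild, \emph{Reflection ideals and mappings between generic submanifolds in complex space}, J. Geom. Anal. 12 (2002), 543--580.

\bibitem[BRZ01]{BRZ01} M. S. Baouendi, L. P. Rothschild, D. Zaitsev, \emph{Equivalences of real submanifolds in complex space}, J. Differential Geom. 59 (2001), 301--351.

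\bibitem[Dam01]{Dam01} S. Damour, \emph{On the analyticity of smooth CR mappings between real-analytic CR manifolds}, Michigan Math. J. 49 (2001), 583--603.

\bibitem[EH77]{EH77} P. M. Eakin, G. A. Harris, \emph{When $\Phi(f)$ convergent implies $f$ is convergent}, Math. Ann. 229 (1977), 201--210.

\bibitem[EKL20]{EKL20} P. Ebenfelt, I. Kossovskiy, B. Lamel, \emph{Regularity of CR-mappings between Fuchsian type hypersurfaces in $\C^2$}, Complex Anal. Synerg. 6 (2020).

\bibitem[GS26]{GS26} X. Gong, L. Stolovitch, \emph{A survey on normal forms of real submanifolds with CR singularity}, arXiv:2605.13157.

\bibitem[HS99]{HS99} P.-F. Hsieh, Y. Sibuya, \emph{Basic theory of ordinary differential equations}, Springer, 1999.

\bibit[HY09]{HY09} X. Huang, W. Yin, \emph{A codimension two CR singular submanifold that is formally equivalent to a symmetric quadric}, Int. Math. Res. Not. (2009), 2789--2828.

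\bibitem[Juh09]{Juh09} R. Juhlin, \emph{Determination of formal CR mappings by a finite jet}, Adv. Math. 222 (2009), 1611--1648.

\bibitem[JL13]{JL13} R. Juhlin, B. Lamel, \emph{On maps between nonminimal hypersurfaces}, Math. Z. 273 (2013), 515--537.

\bibitem[KL16]{KL16} I. Kossovskiy, B. Lamel, \emph{New extension phenomena for solutions of tangential Cauchy--Riemann equations}, Comm. Partial Differential Equations 41 (2016).

\bibitem[KLS22]{KLS22} I. Kossovskiy, B. Lamel, L. Stolovitch, \emph{Equivalence of three-dimensional Cauchy--Riemann manifolds and multisummability theory}, Adv. Math. 397 (2022).

\bibitem[KS16a]{KS16a} I. Kossovskiy, R. Shafikov, \emph{Divergent CR-equivalences and meromorphic differential equations}, J. Eur. Math. Soc. 18 (2016), 2785--2819.

\bibitem[KS16b]{KS16b} I. Kossovskiy, R. Shafikov, \emph{Analytic differential equations and spherical real hypersurfaces}, J. Differential Geom. 102 (2016), 67--126.

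\bibitem[LM18]{LM18} B. Lamel, N. Mir, \emph{Convergence and divergence of formal CR mappings}, Acta Math. 220 (2018), 367--406.

\bibitem[Mal82]{Mal82} B. Malgrange, \emph{Travaux d'\'Ecalle et de Martinet--Ramis sur les syst\`emes dynamiques}, S\'eminaire Bourbaki, exp. 582, Ast\'erisque 92--93 (1982).

\bibitem[Mal89]{Mal89} B. Malgrange, \emph{Sur le th\'eor\`eme de Maillet}, Asymptotic Anal. 2 (1989), 1--4.

\bibitem[MW83]{MW83} J. K. Moser, S. M. Webster, \emph{Normal forms for real surfaces in $\C^2$ near complex tangents and hyperbolic surface transformations}, Acta Math. 150 (1983), 255--296.

\bibitem[PS03]{PS03} M. van der Put, M. F. Singer, \emph{Galois theory of linear differential equations}, Springer, 2003.

\bibitem[Sun10]{Sun10} J.-C. Suny\'e, \emph{A note on CR mappings of positive codimension}, arXiv:1002.2558.

\end{thebibliography}

\end{document}
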